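\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\Ok{{\mathcal O}}
\def\R{{\mathcal R}}
\def\L{{\mathcal L}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\ord{{\rm ord}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Nonlinear membership problems and the growth of Artin functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Theorems of Brian\c con-Skoda type pass from an estimate to an exact solution of a
linear equation. For nonlinear equations the price of this passage is measured by the
Artin function. We prove that Artin functions of polynomial equations reach every
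level of the Ackermann hierarchy, and that the highest level that occurs in $n$
variables is of order $n$. In particular, there is no primitive recursive bound in the
strong Artin approximation theorem, and no primitive recursive test for the solvability
of polynomial equations in convergent power series.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ok$ be the ring of germs of holomorphic functions at the origin in $\C^n$, with
maximal ideal $\m$, and let $a_1,\ldots,a_m,\phi\in\Ok$. By the Brian\c con-Skoda
theorem, \cite{BS}, the equation
\begin{equation}\label{lin}
a_1y_1+\cdots+a_my_m=\phi
\end{equation}
has a solution as soon as $|\phi|\le C|a|^n$. Huneke, \cite{Hun}, proved that this
remains true on a reduced singular space, with an exponent that only depends on the
space; see also \cite{MMRS}. Sznajdman, \cite{Sz}, found a version for non-reduced
spaces, where the estimate is imposed on finitely many derivatives of $\phi$. For
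polynomial data such size conditions yield solutions of singly exponential degree. This
is due to Hickel, \cite{Hick}, in affine space, to Andersson and Wulcan, \cite{AW}, on
reduced varieties, and to Andersson, \cite{And}, on non-reduced ones. Without a size
condition the degrees are doubly exponential at worst, \cite{Her,MM}.

All these results depend on the fact that \eqref{lin} is linear in the unknowns. In this
paper we determine what happens to the effective theory when linearity is given up, for
instance when the generators $a_j$ are unknown as well. Let $f$ be a finite tuple of
polynomials in $x=(x_1,\ldots,x_n)$ and $y=(y_1,\ldots,y_m)$. It is still true that a
strong enough estimate produces an exact solution.

\begin{thm}[Artin, \cite{Ar1,Ar2}]\label{artin}
For each $i\ge1$ there is a number $\beta$, depending only on $n$, $m$, $\deg f$ and
$i$, with the following property. If $\bar y\in\Ok^m$ and
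\begin{equation}\label{size}
|f(x,\bar y(x))|\le C|x|^{\beta},
\end{equation}
then there is $y\in\Ok^m$ such that $f(x,y)=0$ and $y\equiv\bar y$ modulo $\m^i$.
\end{thm}

The smallest such $\beta$ for a given $f$ is denoted by $\beta_f(i)$, and $\beta_f$ is
called the {\it Artin function} of $f$. The condition \eqref{size} means that
$f(x,\bar y)\equiv0$ modulo $\m^\beta$. By \cite{Ar1} one gets the same function if
$\Ok$ is replaced by the ring of formal power series.

For linear equations $\beta_f(i)\le i+{\rm const}$; this is the Artin-Rees lemma. If
$n=1$, then $\beta_f$ is bounded by a linear function, according to Greenberg,
\cite{Gr}. Izumi's theorem is another instance of a linear bound, see \cite{R2}, and
Spivakovsky, \cite{Sp}, conjectured that there always is one. This was disproved by
Rond, \cite{R1}. The equations $y_1^2=y_2^2y_3$ (for $n\ge2$) and $y_1y_2=y_3y_4$ (for
$n\ge3$) have Artin functions of at least quadratic growth, see the survey \cite{R4}. In
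the other direction, the number $\beta$ in Theorem~\ref{artin} is a computable function
of its arguments, \cite{Las,BDLD}, and there are doubly exponential bounds for binomial
equations, \cite{R3}. We know of no earlier example where $\beta_f$ grows faster than a
polynomial.

Define the Ackermann hierarchy by
\begin{equation}\label{ack}
A_0(s)=2s,\qquad A_{k+1}(s)=A_k^{\circ s}(1),\qquad s\ge1,
\end{equation}
where $A^{\circ s}$ is the $s$-fold iterate of $A$. Thus $A_1(s)=2^s$, and $A_2(s)$ is a
tower of exponentials of height $s$. Here is our main result.

\begin{thm}[Main Theorem]\label{main}
Let $k\ge0$ and $n\ge4k+4$. There is a polynomial $F\in\Z[y_1,\ldots,y_m]$, for some
$m$, with the following property. For every $s\ge1$ there is a polynomial mapping
$\phi\colon\C^n\to\C^m$ such that
$$
|F(\phi(x))|\le C|x|^{A_k(s)}\quad\text{near }0,
$$
but no formal mapping $\psi$ with $F(\psi)=0$ has the same $s$-jet as $\phi$. In
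particular,
$$
\beta_F(s+1)>A_k(s),\qquad s\ge1.
$$
\end{thm}

Notice that $F$ does not depend on $s$. So every primitive recursive function is
eventually exceeded by the Artin function of one fixed hypersurface. The level $k$ has
to depend on $n$, and the linear dependence is of the right order:

\begin{thm}\label{upper}
There is an absolute constant $c$ such that, for each $n$ and all sufficiently large $r$,
$$
\beta_f(i)\le A_{n+c}(r)\quad\text{whenever}\quad m,\ \deg f,\ i\le r.
$$
\end{thm}

Theorem~\ref{upper} is obtained by keeping track of the bounds in Artin's own proof, cf.\
\cite{Las}, and we claim no novelty for the method. The point is that, by
Theorem~\ref{main}, the nested induction in that proof cannot be avoided.

\begin{ex}\label{five}
For $n=5$ there is already a system with $\beta_f(s+1)>2^{s-1}$, see
Section~\ref{end}. For $n=12$, Theorem~\ref{main} gives a single equation whose Artin
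function is not bounded by any tower of exponentials of fixed height.
\end{ex}

There is a Nullstellensatz behind Theorem~\ref{artin}. Let the Taylor coefficients of
$y(x)$ be indeterminates, and let $I_\beta$ be the ideal generated by the derivatives
of $f(x,y(x))$ at $0$ of order less than $\beta$. Then $f=0$ has no solution in $\Ok$ if
and only if $1\in I_\beta$ for some $\beta$. Thus, as in \cite{Sz,And}, the problem is
decided by finitely many differential operators, and one can ask for their order.

\begin{cor}\label{null}
(i) For systems without a solution, the least $\beta$ with $1\in I_\beta$ is not bounded
by any primitive recursive function of $n$, $m$ and $\deg f$.

\smallskip\noindent
(ii) No primitive recursive algorithm decides whether a system $f(x,y)=0$ with integer
coefficients has a solution in $\Ok$.

\smallskip\noindent
For each fixed $n$ there is both such a bound and such an algorithm.
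\end{cor}

\begin{remark}
We do not determine the exact level, which lies between $n/4-2$ and $n+c$. Nor do we
decide whether Artin functions are polynomially bounded when $2\le n\le4$.
\end{remark}

To prove Theorem~\ref{main} we let a fixed system of membership relations carry out a
computation of unbounded length. A sequence of $s$ power series can be stored as the
values of a polynomial of degree $s$ at the points $0,\ldots,s-1$. To compare consecutive
terms we must know that an unknown is a polynomial in one variable, and we must be able
to shift that variable. Polynomial equations give no direct access to either property.
We get both on the cone over $\P^1\times\P^1$. The class group of this cone is $\Z$, and
therefore a matrix of rank one on it cannot change its degree under deformation. Its
initial form is a product of forms on the two factors, and these can be compared on the
diagonal and on the graph of a translation. In this way four new variables allow us to
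iterate any system of equations a variable number of times. Since the output can be
used as the length of another iteration, we climb one level in \eqref{ack} for each four
variables.

Encoding of finite sequences by polynomials, and of the integers by polynomial equations,
is classical in the theory of Diophantine sets, see, e.g., \cite{Den}. Nested iteration
of a counting device is the scheme of Mayr and Meyer, \cite{MM}, and of the Ackermann
lower bounds for Petri nets, \cite{CO,Ler}. The quadric cone occurs in Rond's example
above as the equation to be solved; here it also serves as the space on which the
unknowns live.

Section~\ref{prel} fixes notation. The rigidity statement is proved in
Section~\ref{cone}, and the iteration is constructed in Section~\ref{iter}.
Theorem~\ref{main} and Corollary~\ref{null} are proved in Section~\ref{proof}, and
Theorem~\ref{upper} in Section~\ref{up}.

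\section{Preliminaries}\label{prel}

From now on we work with formal power series. The maximal ideal of the ambient ring is
denoted by $\m$, and $\ord$ is the $\m$-adic order.

\subsection{The Ackermann hierarchy}
Each $A_k$ is increasing, and $A_k(s)\ge2s$. From \eqref{ack} we get
\begin{equation}\label{ack2}
A_k^{\circ j}(r)\le A_{k+1}(j+r),\qquad\text{and}\qquad
A_k^{\circ j}(r)\le A_{k+1}(r)\ \text{ if }\ r\ge2j.
\end{equation}
In fact, the first inequality holds since $r\le A_k^{\circ r}(1)$, and the second one
since $A_{k+1}(r)=A_k^{\circ j}(A_{k+1}(r-j))$. It is classical that each $A_k$ is
primitive recursive, and that every primitive recursive function of one variable is
bounded by an iterate of some $A_k$. Hence $k\mapsto A_k(k)$ eventually exceeds every
primitive recursive function.

\subsection{Diophantine relations}
Let $w$ be a finite set of variables and $B=\C[[w]]$. A subset of $B^m$ is
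{\it Diophantine} if it has the form
$$
\{y\in B^m;\ G(w,y,z)=0\text{ for some }z\in B^{m'}\},
$$
where $G$ is a finite tuple of polynomials with integer coefficients. Projections and
finite intersections of Diophantine sets are Diophantine. So are finite unions, since $B$
is a domain. If $P,P_1,\ldots,P_l$ are integer polynomials in $w$ and the unknowns, then
the membership relation $P\in(P_1,\ldots,P_l)$ is Diophantine; one takes the
coefficients as new unknowns.

Given $\R\subset B^m\times B^m$ and $y^0\in B^m$, we say that $y$ is {\it reached from
$y^0$ in $c$ steps} if there are $y^1,\ldots,y^c$ with $y^c=y$ and
$(y^{j-1},y^j)\in\R$ for $1\le j\le c$. We allow $c=0$.

\subsection{The quadric cone}\label{quad}
Let $u=(u_{11},u_{12},u_{21},u_{22})$ be four further variables, and set
$$
q=u_{11}u_{22}-u_{12}u_{21},\qquad \ell_0=u_{21}-u_{12},\qquad
\ell_1=u_{21}-u_{12}-u_{22}.
$$
With $a=(a_1,a_2)$ and $b=(b_1,b_2)$ we have the homomorphism
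$$
\pi\colon B[[u]]\to B[[a,b]],\qquad u_{ij}\mapsto a_ib_j.
$$
For $j=0,1$, let $\pi_j\colon B[[u]]\to B[[a]]$ be $\pi$ followed by the substitution
$b=(a_1+ja_2,a_2)$. Thus $\pi_0$ is restriction to the diagonal in $\P^1\times\P^1$, and
$\pi_1$ is restriction to the graph of $\alpha\mapsto\alpha+1$, where $\alpha=a_1/a_2$.

We use the following standard facts about the restrictions of these mappings to $B[u]$.
The kernel of $\pi$ is $(q)$, and its image is spanned by the forms of bidegree $(l,l)$,
$l\ge0$. The kernel of $\pi_j$ is $(q,\ell_j)$, and its image is spanned by the forms of
even degree. If $\pi$ is followed by the substitution $a_1=0$, or $a_2=0$, then the kernel is
$(u_{11},u_{12})$, or $(u_{21},u_{22})$, respectively.

\section{Matrices of rank one on the quadric cone}\label{cone}

Let $B=\C[[w]]$, with maximal ideal $\n$. For $s\ge1$, let $u^{[s]}$ be the $2\times2$
matrix with entries $u_{ij}^s$. We say that a $2\times2$ matrix $X$ over $B[[u]]$ is a
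{\it $u$-clock of length $s$} if
$$
X\equiv u^{[s]}\quad\text{modulo}\quad \n B[[u]]+(u)^{s+1}.
$$
This is a condition on the restriction of $X$ to $w=0$ only, and there it only involves
the terms of degree at most $s$. The entries of a clock are nonzero.

The next lemma says that, for a matrix of rank one, such a condition at $w=0$ determines
the shape of the initial form for all $w$.

\begin{lma}\label{rigid}
Let $Y$ be an $N\times N$ matrix over $B[[u]]$ whose $2\times2$ minors belong to $(q)$.
Assume that its upper left $2\times2$ block is a $u$-clock of length $s$. Then there are
forms $f_i\in B[a]$ and $g_j\in B[b]$ of degree $s$ such that
\begin{equation}\label{init}
\pi(Y_{ij})\equiv f_i(a)\,g_j(b)\quad\text{modulo}\quad(a,b)^{2s+1},
\qquad1\le i,j\le N.
\end{equation}
Moreover, $f_i\equiv a_i^s$ and $g_i\equiv b_i^s$ modulo $\n$ for $i=1,2$.
\end{lma}

\begin{proof}
The ring $T=B[[a,b]]$ is factorial and $\pi(Y)$ has rank one. Therefore
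$$
\pi(Y_{ij})=\varphi_i\gamma_j,\qquad\varphi_i,\gamma_j\in T,
$$
where $\varphi_1,\ldots,\varphi_N$ have no common factor. Reduce modulo $\n$ and take
initial forms. For $i,j\le2$ the product of the initial forms of $\varphi_i$ and
$\gamma_j$ is $a_i^sb_j^s$. So the first one divides both $a_i^sb_1^s$ and $a_i^sb_2^s$,
and hence it divides $a_i^s$. In the same way the second one divides $b_j^s$. After
rescaling by a constant, we can thus assume that they are equal to $a_i^s$ and $b_j^s$.

Give $a_1,a_2$ weight $1$, give $b_1,b_2$ weight $-1$, and give $B$ weight $0$. The
derivation
$$
\theta=a_1\frac{\partial}{\partial a_1}+a_2\frac{\partial}{\partial a_2}
-b_1\frac{\partial}{\partial b_1}-b_2\frac{\partial}{\partial b_2}
$$
multiplies each monomial by its weight, and it annihilates the image of $\pi$. Since
$\theta(\varphi_i\gamma_1)=0$, we have $\theta\varphi_i=\lambda\varphi_i$ for all $i$,
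where $\lambda=-\theta\gamma_1/\gamma_1$. Thus the denominator of $\lambda$, in lowest
terms, divides all the $\varphi_i$, and so $\lambda\in T$.

Let $\lambda_l$ be the part of $\lambda$ of weight $l$, and set
$\mu=\sum_{l\ne0}\lambda_l/l$. Then $\mu\in(a,b)$ and $\lambda=\lambda_0+\theta\mu$. We
replace $\varphi_i$ by $e^{-\mu}\varphi_i$ and $\gamma_j$ by $e^{\mu}\gamma_j$. This does
not affect the initial forms above, and now
$$
\theta\varphi_i=\lambda_0\varphi_i.
$$
Multiplication by $\lambda_0$ preserves weights. The part $\varphi_{1,s}$ of
$\varphi_1$ of weight $s$ therefore satisfies $s\varphi_{1,s}=\lambda_0\varphi_{1,s}$. It
is nonzero, since it contains the monomial $a_1^s$. We conclude that $\lambda_0=s$.

Hence $\theta\varphi_i=s\varphi_i$ and $\theta\gamma_j=-s\gamma_j$ for all $i$ and $j$.
This means that $\varphi_i$ only contains terms of bidegree $(s+l,l)$, and that $\gamma_j$
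only contains terms of bidegree $(l,s+l)$, where $l\ge0$. Let $f_i$ and $g_j$ be the parts
with $l=0$.
\end{proof}

\begin{remark}
The singularity is essential. On a smooth germ, a tuple such as $(u_1^s,u_2^s)$ has the
deformation $(u_1^s-w,u_2^s)$, whose order in $u$ drops to zero. In the lemma, the weight
$s$ represents a divisor class on the cone, and this class cannot move.
\end{remark}

\section{Iteration of a Diophantine relation}\label{iter}

The following theorem is the main step. Notice that the equations that define $\L$ are
independent of $s$.

\begin{thm}\label{loop}
Let $B=\C[[w]]$, let $\R\subset B^m\times B^m$ be Diophantine, and let
$y^0\in\Z[w]^m$. There is a Diophantine set $\L\subset B[[u]]^{2\times2}\times B[[u]]^m$
such that the following holds for every $s\ge1$:

\smallskip\noindent
(i) If $(X,\eta)\in\L$ and $X$ is a $u$-clock of length $s$, then $\eta|_{u=0}$ is
reached from $y^0$ in fewer than $s$ steps.

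\smallskip\noindent
(ii) If $\eta\in B^m$ is reached from $y^0$ in fewer than $s$ steps, then
$(u^{[s]},\eta)\in\L$.
\end{thm}

\begin{proof}
Choose integer polynomials $G_\nu$ such that $(y',y)\in\R$ if and only if there is
$z\in B^{m'}$ with $G_\nu(w,y',y,z)=0$ for all $\nu$. Let $N=3+m+m'$. For a vector
$\xi=(\xi_1,\ldots,\xi_N)$ we write
$$
y(\xi)=(\xi_4,\ldots,\xi_{3+m}),\qquad z(\xi)=(\xi_{4+m},\ldots,\xi_N).
$$
Let $H(\xi,\xi')$ run through the finitely many polynomials
\begin{equation}\label{H}
\big(y_l(\xi)-y^0_l\big)\,\xi_3',\qquad
\big(y_l(\xi)-y^0_l\big)\,G_\nu\big(w,y(\xi'),y(\xi),z(\xi)\big).
\end{equation}
Since $B$ is a domain, they all vanish at $\xi,\xi'\in B^N$ if and only if
\begin{equation}\label{alt}
y(\xi)=y^0,\quad\text{or}\quad\xi'_3=0\ \text{ and }\
G_\nu\big(w,y(\xi'),y(\xi),z(\xi)\big)=0\ \text{ for all }\nu.
\end{equation}
Let $e\ge1$ bound their degrees in $(\xi,\xi')$. For an $N\times N$ matrix $Y$, with
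second column $Y_{\bullet2}$ and second row $Y_{2\bullet}$, set
$$
\widetilde H(Y)=Y_{22}^e\,H\big(Y_{\bullet2}/Y_{22},\,Y_{2\bullet}/Y_{22}\big).
$$
This is a form of degree $e$ in the entries of $Y$, with coefficients in $\Z[w]$.

We let $(X,\eta)\in\L$ if there is an $N\times N$ matrix $Y$ over $B[[u]]$, with upper
left block $X$, such that
\begin{align}
&\text{all $2\times2$ minors of $Y$ are in }(q),\label{e1}\\
&Y_{i2}-Y_{2i}\in(q,\ell_0),\qquad1\le i\le N,\label{e2}\\
&Y_{31}-Y_{11}\in(u_{21},u_{22}),\label{e3}\\
&Y_{32}\in(u_{11},u_{12}),\qquad Y_{3+l,2}-\eta_lY_{22}\in(u_{11},u_{12}),
\qquad1\le l\le m,\label{e4}\\
&\widetilde H(Y)\in(q,\ell_1,Y_{32})\quad\text{for each $H$ in \eqref{H}}.\label{e5}
\end{align}
These are membership relations, so $\L$ is Diophantine.

\smallskip
To prove (i), assume that $X$ is a clock of length $s$. In view of \eqref{e1} we can
apply Lemma~\ref{rigid}; let $f_i$ and $g_j$ be the resulting forms. For $\alpha\in\Z$
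the elements $f_2(\alpha,1)$ and $g_2(\alpha,1)$ are congruent to $1$ modulo $\n$, and so
they are units in $B$. We can therefore define $\xi(\alpha)\in B^N$ by
$$
\xi_i(\alpha)=f_i(\alpha,1)/f_2(\alpha,1).
$$
We now compare the terms of degree $2s$ in \eqref{e2}, \eqref{e3} and \eqref{e4}, using
\eqref{init}. If we apply $\pi_0$ to \eqref{e2} we get $f_i(a)g_2(a)=f_2(a)g_i(a)$. Hence
\begin{equation}\label{same}
\xi_i(\alpha)=g_i(\alpha,1)/g_2(\alpha,1)
\end{equation}
as well. If we apply $\pi$ to \eqref{e3} and set $a_2=0$, we get $f_3(1,0)=f_1(1,0)$,
which is a unit. In particular $f_3\ne0$, so the polynomial $f_3(\cdot,1)$ has at most
$s$ zeros in the domain $B$. If we apply $\pi$ to \eqref{e4} and set $a_1=0$, we get
\begin{equation}\label{start}
\xi_3(0)=0,\qquad y(\xi(0))=\eta|_{u=0}.
\end{equation}

By \eqref{e5}, $\pi_1(Y_{32})$ divides $\pi_1(\widetilde H(Y))$ in $B[[a]]$. The initial
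form of $\pi_1(Y_{32})$ with respect to $a$ is $f_3(a)g_2(a_1+a_2,a_2)$, since this
product is nonzero. The series $\pi_1(\widetilde H(Y))$ has order at least $2se$ in $a$,
and its part of degree $2se$ is $\widetilde H$ evaluated at the matrix
$\big(f_i(a)g_j(a_1+a_2,a_2)\big)$. This part is either zero or the initial form. Since
initial forms are multiplicative, it is divisible by $f_3(a)$ in both cases. We evaluate
at $a=(\alpha,1)$, divide by the unit $(f_2(\alpha,1)g_2(\alpha+1,1))^e$, and use
\eqref{same}. The result is that
$$
\xi_3(\alpha)=0\quad\Longrightarrow\quad
H\big(\xi(\alpha),\xi(\alpha+1)\big)=0\ \text{ for all }H.
$$
According to \eqref{alt}, if $\xi_3(\alpha)=0$ and $y(\xi(\alpha))\ne y^0$, then
$$
\xi_3(\alpha+1)=0\qquad\text{and}\qquad
\big(y(\xi(\alpha+1)),\,y(\xi(\alpha))\big)\in\R.
$$
By \eqref{start} we can apply this successively for $\alpha=0,1,\ldots$, as long as
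$y(\xi(\alpha))\ne y^0$. The numbers $0,1,\ldots,s$ cannot all be zeros of $\xi_3$, so
the process stops at some $c\le s-1$. Then
$$
y^0=y(\xi(c)),\ \ y(\xi(c-1)),\ \ldots,\ \ y(\xi(0))=\eta|_{u=0}
$$
is the required chain.

\smallskip
To prove (ii), let $y^0,y^1,\ldots,y^c=\eta$ be a chain with $c\le s-1$, and choose
$z^j$ such that $G_\nu(w,y^{j-1},y^j,z^j)=0$ for $1\le j\le c$. We define a vector
$\xi(\alpha)$ of polynomials in $B[\alpha]$ of degree at most $s$. Let
$$
\xi_1=\alpha^s,\qquad\xi_2=1,\qquad\xi_3=\alpha(\alpha-1)\cdots(\alpha-s+1).
$$
By Lagrange interpolation, choose the other components so that
$(y(\xi(\alpha)),z(\xi(\alpha)))$ equals $(y^{c-\alpha},z^{c-\alpha})$ for the integers
$0\le\alpha<c$, and equals $(y^0,0)$ for the integers $c\le\alpha\le s-1$. Set
$f_i(a)=a_2^s\,\xi_i(a_1/a_2)$, and choose $Y_{ij}\in B[u]$ with
$\pi(Y_{ij})=f_i(a)f_j(b)$. We can take $Y_{ij}=u_{ij}^s$ for $i,j\le2$.

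The relations \eqref{e1}--\eqref{e4} follow at once from the description of the kernels
in Section~\ref{quad}. For each $H$, the polynomial $H(\xi(\alpha),\xi(\alpha+1))$ has
degree at most $se$, and it vanishes at $\alpha=0,\ldots,s-1$ by \eqref{alt}. So it is
equal to $\xi_3(\alpha)W(\alpha)$, where $W\in B[\alpha]$ has degree at most $s(e-1)$.
Hence
$$
\pi_1(\widetilde H(Y))=\pi_1(Y_{32})\cdot a_2^{2s(e-1)}W(a_1/a_2).
$$
The last factor is a form of even degree, so it is the image under $\pi_1$ of an element
of $B[u]$. This proves \eqref{e5}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{The relations $\R_k$}
Let $v,u^{(1)},u^{(2)},\ldots$ be disjoint groups of four variables, each indexed as in
Section~\ref{quad}, and let
$$
O_k=\C[[v,u^{(1)},\ldots,u^{(k)}]].
$$
This is a power series ring in $4k+4$ variables. Any one of the groups can play the role
of $u$ in Section~\ref{cone}, with all the other variables as $w$.

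\begin{prop}\label{levels}
For each $k\ge0$ there is a Diophantine relation $\R_k$ between $2\times2$ matrices over
$O_k$ such that, for every $s\ge1$:

\smallskip\noindent
(i) If $(X,X')\in\R_k$ and $X$ is a $v$-clock of length $s$, then $X'$ is a $v$-clock of
length at most $A_k(s)$.

\smallskip\noindent
(ii) The pair $(v^{[s]},v^{[A_k(s)]})$ belongs to $\R_k$.
\end{prop}

\begin{proof}
For $k=0$ we take the relation $X'_{ij}=X_{ij}^2$. Assume that $\R_k$ is constructed, and
write $u=u^{(k+1)}$. We apply Theorem~\ref{loop} twice in the ring $O_{k+1}$.

First we regard $O_{k+1}$ as $B[[v]]$, with $B=\C[[u^{(1)},\ldots,u^{(k+1)}]]$. We use
$v$ as the cone variables, the relation $Z'_{ij}=u_{ij}Z_{ij}$ between $2\times2$
matrices over $B$, and the starting point $u^{[2]}$. The only matrix that is reached in
$c$ steps is $u^{[c+2]}$. Let $\L'$ be the resulting Diophantine set.

Then we regard $O_{k+1}$ as $O_k[[u]]$. We use $u$ as the cone variables, the relation
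$\R_k$, and the starting point $v^{[1]}$. Let $\L''$ be the resulting set. Define
$$
\R_{k+1}=\{(X,X');\ (X,Z)\in\L'\text{ and }(Z,X')\in\L''\text{ for some }Z\}.
$$

Assume that $X$ is a $v$-clock of length $s$, and that $Z$ and $X'$ are as in this
definition. By Theorem~\ref{loop}~(i), $Z|_{v=0}=u^{[r]}$ for some $r\le s+1$. Thus $Z$
is a $u$-clock of length $r$; recall that this property does not involve the dependence
on $v$. By Theorem~\ref{loop}~(i) again, $X'|_{u=0}$ is reached from $v^{[1]}$ by at most
$s$ steps of $\R_k$. The induction hypothesis shows that it is a $v$-clock of length at
most $A_k^{\circ s}(1)=A_{k+1}(s)$. Then so is $X'$, and (i) follows.

By Theorem~\ref{loop}~(ii), $(v^{[s]},u^{[s+1]})\in\L'$. By the induction hypothesis,
$v^{[A_{k+1}(s)]}$ is reached from $v^{[1]}$ by $s$ steps of $\R_k$, and so
$(u^{[s+1]},v^{[A_{k+1}(s)]})\in\L''$. This gives (ii).
\end{proof}

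The construction is explicit. The equations that define $\R_k$ are computed from $k$ by
a primitive recursive procedure.

\subsection{End of proof of Theorem~\ref{main}}\label{end}
We can assume that $n=4k+4$, since additional variables can be set equal to zero in any
exact solution. Let $x$ be the variables of $O_k$. Consider the system $f(x,y)=0$ that
consists of the equations defining $\R_k$ and the equation
\begin{equation}\label{last}
X'_{11}=0.
\end{equation}
Its unknowns $y$ are the entries of $X$ and $X'$ and the auxiliary unknowns of $\R_k$.

Fix $s\ge1$. By Proposition~\ref{levels}~(ii) there is a tuple $\bar y$, with
$X=v^{[s]}$ and $X'=v^{[A_k(s)]}$, that satisfies all the equations except \eqref{last}.
Thus
$$
f(x,\bar y)\equiv0\quad\text{modulo}\quad\m^{A_k(s)}.
$$
Suppose that $y$ is an exact solution and that $y\equiv\bar y$ modulo $\m^{s+1}$. Then its
component $X$ is a $v$-clock of length $s$. By Proposition~\ref{levels}~(i), its
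component $X'$ is a $v$-clock too, and this contradicts \eqref{last}. So there is no such
solution, and $\beta_f(s+1)>A_k(s)$.

It remains to pass to one equation with constant coefficients. For power series $h_1$ and
$h_2$, the series $h_1^2+x_1h_2^2$ vanishes only if $h_1=h_2=0$, because the orders of the
two terms have different parity. Its order is at least $\min(\ord h_1,\ord h_2)$. By
repeated use of this expression we replace $f$ by a single integer polynomial $F(x,y)$.
It has the same exact solutions as $f$, and $\ord F(x,\bar y)\ge A_k(s)$.

We now regard all the arguments of $F$ as unknowns. Let $\phi$ be the Taylor polynomial
of $(x,\bar y)$ of degree $A_k(s)$. Then $\ord F(\phi)\ge A_k(s)$. Suppose that
$\psi=(\zeta,y)$ has the same $s$-jet as $\phi$ and that $F(\psi)=0$. Since
$\zeta\equiv x$ modulo $\m^{s+1}$, the substitution $x\mapsto\zeta$ is an automorphism
$\sigma$ of $O_k$ that induces the identity modulo $\m^{s+1}$. But then
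$F(x,\sigma^{-1}y)=0$ and $\sigma^{-1}y\equiv\bar y$ modulo $\m^{s+1}$, which we have seen
to be impossible. This proves Theorem~\ref{main}.

\smallskip
For Example~\ref{five}, apply Theorem~\ref{loop} to $B=\C[[t]]$, with the step
$y\mapsto y^2$ and the starting point $t$. Add the equation $\eta=0$ to those of $\L$.
The pair $(u^{[s]},t^{2^{s-1}})$ extends to a solution modulo $\m^{2^{s-1}}$. There is no
exact solution in which $X$ is a clock, since $\eta|_{u=0}$ would then be a power of $t$.

\subsection{Proof of Corollary~\ref{null}}
Add the equations $X=v^{[k]}$ to the system $f$ in Section~\ref{end}. The new system has
no solution, but it has one modulo $\m^{A_k(k)}$. Hence $1\notin I_{A_k(k)}$. Since the
number of variables, the number of unknowns and the degree are primitive recursive in
$k$, part (i) follows.

For (ii), consider a counter machine that starts with empty counters. We represent a
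configuration by an integer vector that lists the state and the counters. Over
$B=\C[[u^{(1)},\ldots,u^{(k)}]]$ one step of the machine is described by a Diophantine
relation. Indeed, it is a finite union, over the instructions, of systems of linear
equations, where the test that a counter $y_l$ is nonzero is written $y_lz=1$. A chain
that begins at the initial configuration is just an initial segment of the run. Let $\L$
be the set given by Theorem~\ref{loop} for this relation, with cone variables $v$, and
consider the system
$$
(v^{[k]},X')\in\R_k,\qquad(X',\eta)\in\L,\qquad
\text{the state of $\eta$ is the halting state}.
$$
By Proposition~\ref{levels} and Theorem~\ref{loop}, it is solvable if and only if the
machine halts in fewer than $A_k(k)$ steps. It is well known that the latter question has
no primitive recursive decision procedure, see, e.g., \cite{Sch}. (Otherwise a diagonal
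machine could compute the prediction about itself in fewer than $A_k(k)$ steps, for large
$k$, and then act against it.) Thus (ii) is proved.

For fixed $n$, Theorem~\ref{upper} gives a primitive recursive bound $\beta$ for
$\beta_f(1)$. The system has no solution if and only if $1\in I_\beta$, and this can be
decided primitive recursively by \cite{Her}.

\section{Proof of Theorem~\ref{upper}}\label{up}

We follow Artin, \cite[Section~6]{Ar2}. Two classical results are needed.

The first one is due to Hermann, \cite{Her}, and Seidenberg, \cite{Sei}. There is a
primitive recursive function $E$ with the following property. Let $I$ and $J$ be ideals
in a polynomial ring over $\C$ in at most $r$ variables, generated in degree at most $r$.
Then $I:J$, the elimination ideals of $I$, and the minimal primes of $I$ are generated in
degree at most $E(r)$. Moreover, $I$ contains a product of at most $E(r)$ of its minimal
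primes, repetitions allowed.

The second one is Tougeron's implicit function theorem, see \cite[Section~5]{Ar2}. Let
$f_1,\ldots,f_h\in\C[x,y]$, and let $\delta$ be an $h\times h$ minor of
$\partial f/\partial y$. If $y\in\C[[x]]^m$, $N\ge1$, and
$f_j(x,y)\in\delta(x,y)^2\m^N$ for all $j$, then there is an exact solution that is
congruent to $y$ modulo $\m^N$.

\smallskip
The Artin function of a system only depends on the ideal $I\subset\C[x,y]$ that it
generates. Let $b_n(r)$ be the supremum of $\beta_I(r)$ over all $I$ with $m\le r$ that
are generated in degree at most $r$. Choose $c_0$ such that $E$ is bounded by an iterate
of $A_{c_0}$. We claim that $b_n$ is bounded by an iterate of $A_{c_0+n}$. In view of
\eqref{ack2} this proves the theorem, with $c=c_0+1$. Since $b_0=1$, we can assume that
$n\ge1$ and that the claim holds for $n-1$.

Let $b(r,l)$ be the same supremum, taken over the ideals whose zero set has dimension
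less than $l$. Then $b(r,0)=1$ and $b_n(r)=b(r,n+r+1)$. Let $I$ be one of the ideals in
the definition of $b(r,l+1)$, and let $\p$ be a minimal prime of $I$, of height $h$.

If $\p\ne0$ and $\p\cap\C[x]=0$, the Jacobian criterion over $\C(x)$ gives generators
$f_1,\ldots,f_h\in\p$ and a minor $\delta\notin\p$ of $\partial f/\partial y$. The $f_j$
generate $\p$ after localization at $\p$, so there is $g\notin\p$ such that
$g\p\subset(f_1,\ldots,f_h)$. There is a number $r_1\ge r$, bounded by a fixed iterate of
$A_{c_0}$ applied to $n+r$, that bounds the number of primes in the product above, the
degrees of generators of $\p$ and $\p\cap\C[x]$, and the degree of $\delta g$. Set
$$
N=r_1+b(r_1,l),\qquad N_1=3N+b_{n-1}(6N^2).
$$
We shall prove that
\begin{equation}\label{prime}
\beta_\p(r)\le N_1.
\end{equation}
This is clear if $\p=0$. It is also clear if $\p\cap\C[x]\ne0$, because $\p$ then has no
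solution modulo $\m^{r_1+1}$. In the remaining case, let $\bar y$ be a solution of $\p$
modulo $\m^{N_1}$. We suppress the argument $x$.

If $\ord(\delta g)(\bar y)\ge N$, then $\bar y$ solves $\p+(\delta g)$ modulo $\m^N$. The
zero set of this ideal has dimension less than $l$, so there is an exact solution
congruent to $\bar y$ modulo $\m^r$. We can therefore assume that $\delta(\bar y)$ and
$g(\bar y)$ have order less than $N$. It is then enough to find $y$ such that
\begin{equation}\label{goal}
y\equiv\bar y\ \text{ modulo }\m^{3N},\qquad
f_j(y)\in\big(\delta(y)^2\big),\quad1\le j\le h.
\end{equation}
In fact, then $\ord f_j(y)\ge3N$ and $\ord\delta(y)<N$, so that
$f_j(y)\in\delta(y)^2\m^N$. Tougeron's theorem gives $y'\equiv\bar y$ modulo $\m^N$ with
$f_j(y')=0$ for all $j$. Since $g(y')\ne0$, this is a solution of $\p$.

Let $e=2\,\ord\delta(\bar y)<2N$. If $e=0$ we take $y=\bar y$. Otherwise, after a linear
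change of the variables $x=(x',x_n)$, the series $\delta(\bar y)^2$ is a unit times a
Weierstrass polynomial $\overline W$ in $x_n$, of degree $e$ and of order $e$. Write
$\bar y=\bar z+\overline W\bar h$, where the components of $\bar z$ are polynomials in
$x_n$ of degree less than $e$. We regard the coefficients of a monic polynomial $W$ of
degree $e$, and of a tuple $z$ of polynomials of degree less than $e$, as unknowns in
$\C[[x']]$. Consider the system that expresses that $W$ divides $\delta(z)^2$ and all the
$f_j(z)$. It is obtained by equating the coefficients of the remainders to zero. It has
at most $6N^2$ unknowns and degree at most $6N^2$.

Since the order of $\overline W$ equals its degree, division by $\overline W$ takes a
series of order at least $N_1$ to a remainder of order at least $N_1$. It follows that
$(\overline W,\bar z)$ solves the new system up to order $N_1-e\ge b_{n-1}(6N^2)$. Thus
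there is an exact solution $(W,z)$ that agrees with it modulo $(x')^{3N}$. Let
$y=z+W\bar h$. Then $y\equiv\bar y$ modulo $\m^{3N}$, and $W$ divides $\delta(y)^2$ and
all the $f_j(y)$. Both $W$ and $\delta(y)^2$ have order $e$, so they generate the same
ideal. This gives \eqref{goal}, and hence \eqref{prime}.

A solution of $I$ modulo $\m^{r_1N_1}$ solves one of the minimal primes of $I$ modulo
$\m^{N_1}$. Therefore $b(r,l+1)\le r_1N_1$. By the induction hypothesis there is thus an
iterate $G$ of $A_{c_0+n-1}$, depending only on $n$, such that
$$
b(r,l+1)\le G\big(G(r)+b(G(r),l)\big).
$$
Since $G(r)\ge2r$, it follows by induction on $l$ that $b(r,l)\le G^{\circ3l}(r)$. We
take $l=n+r+1$ and use \eqref{ack2}, and find that $b_n(r)\le A_{c_0+n}(Cr)$, where $C$
only depends on $n$. The right hand side is bounded by an iterate of $A_{c_0+n}$. This
proves the claim and Theorem~\ref{upper}.

\end{document}
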